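# Rigid cohomology of singular varieties via the overconvergent de Rham–Witt complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational overconvergent de Rham–Witt complex computes the rigid cohomology of every separated scheme of finite type over a perfect field of characteristic $p$, with coefficients in any overconvergent isocrystal. No smoothness is assumed. The main step is that the rational de Rham–Witt sheaves, ordinary and overconvergent, satisfy cohomological h-descent. Resolution of singularities is not used. As a consequence, the Berthelot–Bloch–Esnault description of the slope $<1$ part of rigid cohomology extends to all slopes.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p>0$. Put $W=W(k)$ and $K=W[1/p]$, and let $\sigma$ be the Frobenius of $W$. A *variety* is a separated $k$-scheme of finite type, possibly reducible or non-reduced.

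### Previous results

Davis, Langer and Zink [DLZ] constructed the overconvergent de Rham–Witt complex and proved
$$R\Gamma_{\rm rig}(X/K)\simeq R\Gamma(X,W^\dagger\Omega^\bullet_X)\otimes\mathbb Q$$
for smooth quasi-projective $X$. Lawless [La] extended this to all smooth varieties. Ertl's preprint [Er] treats coefficients on smooth quasi-projective varieties. Gregory and Langer [GL] treat a logarithmic variant for semistable varieties.

For general singular varieties, Berthelot, Bloch and Esnault [BBE] identified the slope $<1$ part of compactly supported rigid cohomology with Witt vector cohomology. Berthelot [Ber] computed all of that cohomology by a de Rham–Witt complex with coefficients on a smooth ambient scheme, and left open the description of the higher slopes. Nakkajima [Na] describes slopes using auxiliary hypercoverings.

Cohomological h-descent for $W\Omega^i_{\mathbb Q}$ is known for $i=0$ [BBE, BS]. For $i>0$, Ertl and Miller [EM] proved it on smooth varieties in cohomological degree $0$, and in all degrees assuming strong resolution of singularities. They left the unconditional statement open.

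### New results

For a finitely generated $k$-algebra $A$, define $W^\dagger\Omega_A\subset W\Omega_A$ by the recipe of [DLZ]: it is the image of $W^\dagger\Omega_P$ for a surjection $P\to A$ from a polynomial ring. Let $W^\dagger\Omega_X$ be the associated Zariski sheaf. A subscript $\mathbb Q$ means $\otimes\,\mathbb Q$.

**Theorem A.** *For every variety $X$ there is a functorial quasi-isomorphism*
$$R\Gamma_{\rm rig}(X/K)\xrightarrow{\ \sim\ }R\Gamma(X,W^\dagger\Omega^\bullet_X)\otimes\mathbb Q .$$
*More generally, an overconvergent isocrystal $E$ on $X/K$ determines a $W^\dagger\mathcal O_{X,\mathbb Q}$-module with integrable connection $E^W$, finite projective on affine opens, and a quasi-isomorphism*
$$R\Gamma_{\rm rig}(X/K,E)\xrightarrow{\ \sim\ }R\Gamma(X,E^W\otimes W^\dagger\Omega^\bullet_{X,\mathbb Q}),$$
*functorial in $(X,E)$. No Frobenius structure on $E$ is required.*

**Theorem B.** *Let $\mathcal F^i(A)$ denote either $W\Omega^i_A[1/p]$ or $W^\dagger\Omega^i_A[1/p]$. Then $\mathcal F^i$ is an h-sheaf on affine varieties, and so extends to an h-sheaf on all varieties. For every variety $X$ and all $i,j$,*
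$$H^j_{\rm Zar}(X,\mathcal F^i)\cong H^j_{\rm h}(X,\mathcal F^i).$$
*These groups vanish if $X$ is affine and $j>0$.*

**Corollary C.** *Let $X$ be a proper variety and $Z\subset X$ a closed subscheme, possibly empty. Put $W\Omega^i_{X,Z}=\ker(W\Omega^i_X\to W\Omega^i_Z)$. Then, for all $n$ and $i$, the part of $H^n_{{\rm rig},c}((X\setminus Z)/K)$ with slopes in $[i,i+1)$ is isomorphic to*
$$H^{n-i}(X,W\Omega^i_{X,Z})\otimes\mathbb Q,$$
*compatibly with Frobenius.*

Theorem A removes the smoothness hypothesis from the theorems of Davis–Langer–Zink, Lawless and Ertl, and its proof does not use those theorems. Theorem B settles the problem of Ertl and Miller, and covers singular varieties as well. The case $i=0$ of Corollary C is the theorem of [BBE].

### Method

We derive $\mathcal F^i$ from polynomial rings. Three explicit computations show that the derived functor satisfies h-descent. Alterations then show that it equals the underived functor. This reduces Theorem A to Galois covers of affine space.

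The use of derived base change and nil-invariance to obtain descent is inspired by [KST, LT]. Passing to perfections to remove derived structure is an idea of [BS].

### Conventions and standard facts

The h-topology is generated by open covers and proper surjections. A *sheaf* with values in the derived $\infty$-category $\mathcal D(K)$ is a presheaf satisfying Čech descent. A map of sheaves with values in $\mathcal D^{\ge0}(K)$ is an equivalence if it is an isomorphism on cohomology sheaves. We write $\pi_n=H^{-n}$. Polynomial rings have finitely many variables.

We use the following facts about the de Rham–Witt complex.

* **(W1)** $W_m\Omega_A$ is a quotient of $\Omega_{W_m(A)}$, and $W\Omega=\varprojlim W_m\Omega$ preserves surjections. One has $FV=VF=p$, and the absolute Frobenius acts on $W\Omega^i$ by $p^iF$ [Il, I].
* **(W2)** $W_m\Omega^i$ is an étale sheaf. On a smooth variety, restriction of its sections to a dense open is injective [Il, I.1.14, I.3.9].
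* **(W3)** For a finite surjection $f:Y\to X$ of connected smooth affine varieties there is a map of Zariski sheaves $\mathrm{tr}:f_*W\Omega^i_Y\to W\Omega^i_X$ with $\mathrm{tr}\circ f^*=\deg f$ ([Gr, II]; see also [CR, §2]).

## 2. Weights

Call $Q=k[T_1,\dots,T_n][T_j^{-1}:j\in J]$ a *toric algebra*. We recall the description of its de Rham–Witt complex from [Il, I.2].

Let $\Lambda$ be the exterior algebra over $W$ on the symbols $\ell_j=d\log T_j$. For a *weight* $w\in\mathbb Z[1/p]^n$ put $|w|=\sum|w_j|$ and
$$d(T^w\alpha)=T^w\Big(\sum_j w_j\ell_j\Big)\wedge\alpha,\qquad I_w=\{\omega\in T^w\Lambda: d\omega\in T^w\Lambda\}.$$
The differential graded algebra $I=\bigoplus_w I_w$ has operators $F(T^w\alpha)=T^{pw}\sigma(\alpha)$ and $V=pF^{-1}$.

Define a projector $\rho_j$ on $I$ as follows. It is the identity on weights with $w_j>0$ and zero on weights with $w_j<0$. On weights with $w_j=0$ it deletes the terms involving $\ell_j$. These projectors commute with each other and with $d,F,V$. Let $I_Q$ be the image of $\prod_{j\notin J}\rho_j$. Then
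$$W_m\Omega_Q=I_Q/(V^mI_Q+dV^mI_Q),\qquad [T_j]=T_j. \tag{2.1}$$
So $W_m\Omega_Q$ is graded by weights. It is a graded direct summand of the de Rham–Witt complex of the full Laurent polynomial ring, cut out by the $\rho_j$ with $j\notin J$.

Say that $\omega\in W\Omega_Q$ has *linear growth* if there is a constant $C$ such that, for every $m\ge1$, its image in $W_m\Omega_Q$ involves only weights with $|w|\le Cm$. Such elements form a differential graded subalgebra stable under $F$, $V$ and the $\rho_j$.

For a polynomial ring $P$ this subalgebra is $W^\dagger\Omega_P$. Indeed, the condition in [DLZ] is that $\operatorname{ord}_V\xi-\epsilon|w|$ be bounded below for some $\epsilon>0$, where $\xi$ and $w$ run over the coefficients and weights of the basic Witt differentials in $\omega$. Such a differential survives in $W_m\Omega_P$ exactly when $\operatorname{ord}_V\xi<m$.

**Lemma 2.1.**

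1. *The weights of the Teichmüller lift $[a]$ of a polynomial $a$ lie in the convex hull of the exponents of $a$.*
2. *A $k$-algebra map of polynomial rings preserves linear growth. If it is graded for some positive degrees of the variables, it preserves the corresponding total degree on $W_m\Omega$.*
3. *For a toric algebra $Q$, the complex $W^\dagger\Omega_Q$ consists of the elements of linear growth.*

Part 2 shows that $W^\dagger\Omega_A$ is independent of the presentation and functorial in $A$.

*Proof.* (1) By homogeneity of the Witt addition polynomials, $[Y_1+\dots+Y_r]\in W_m(k[Y])$ is a sum of terms $V^s[cY^\beta]$ with $|\beta|=p^s$. Substitute the terms of $a$ for the $Y_l$.

(2) The group $W_m\Omega^i_P$ is spanned by the homogeneous elements
$$V^{s_0}[a_0]\,dV^{s_1}[a_1]\cdots dV^{s_i}[a_i],$$
where the $a_l$ are scalar multiples of monomials. By (1), a map sending the variables to polynomials of degree at most $D$ multiplies $|w|$ by at most $D$. The graded assertion follows in the same way.

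(3) The presentation of $Q$ by the $T_j$ and $T_j^{-1}$ does not increase $|w|$. This gives one inclusion.

Conversely, let $\omega$ have linear growth. For each $j\in J$, split $\omega$ into four parts: $w_j>0$; $w_j<0$; $w_j=0$ without $\ell_j$; and $w_j=0$ with $\ell_j$. This splitting is compatible with (2.1). It writes $\omega$ as a finite sum of terms $\ell_{j_1}\cdots\ell_{j_r}\omega'$, where $j_1,\dots,j_r\in J$ and $\omega'$ is an element of linear growth over a polynomial subring $k[T_1^{\epsilon_1},\dots,T_n^{\epsilon_n}]\subset Q$, with $\epsilon_j=\pm1$. Finally, $\ell_j=[T_j^{-1}]\,d[T_j]$ lies in $W^\dagger\Omega_Q$ for $j\in J$. ∎

## 3. Three computations

In §§3–6, $\mathcal F^i$ denotes either functor of Theorem B.

**Lemma 3.1 (polar parts).** *Let $x_1,\dots,x_r,y_1,\dots,y_r$ be distinct non-inverted variables of a toric algebra $Q$, and put $g=\sum x_jy_j$. Let $Q'$ be obtained by inverting all the $x_l$, and $Q'_j$ by inverting all of them except $x_j$. Then $[1-g]$ acts bijectively on*
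$$H=\mathcal F^i(Q')\Big/\sum_j\mathcal F^i(Q'_j).$$

*Proof.* Let $H_m$ be the corresponding quotient of $W_m\Omega^i_{Q'}$. It is a weight-graded $W_m(Q)$-module. The projector $\prod_j(1-\rho_{x_j})$ identifies $H$ with $(\varprojlim H_m)[1/p]$, or with its part of linear growth.

Let $\delta(w)$ be the sum of the $x_j$-coordinates of $w$. All weights of $H_m$ satisfy $\delta(w)\le0$.

Put $\nu=1-[1-g]$. Its weight-zero component vanishes. By Lemma 2.1(1), its weights are nonnegative and satisfy $|w|=2\delta(w)>0$. Hence $\nu$ acts locally nilpotently on $H_m$, and $\sum_n\nu^n$ inverts $[1-g]$ there. These inverses are compatible as $m$ varies.

Suppose $\omega\in H_m$ has weights with $|w|\le b$. The components of $\nu^n$ with $\delta>b$ kill $\omega$. So $\sum_n\nu^n\omega$ has weights with $|w|\le3b$, and the inverse preserves linear growth. ∎

Consider the coordinate rings of the plane, of the two charts of its blow-up at the origin, and of their intersection:
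$$R_0=k[x,y],\quad R_1=k[x,y/x],\quad R_2=k[y,x/y],\quad R_{12}=k[x,(y/x)^{\pm1}].$$
Put $\bar R_\alpha=R_\alpha/(x,y)$.

**Lemma 3.2 (blow-up).** *For a polynomial ring $P$, let $M_\alpha$ be the kernel of the surjection $\mathcal F^i(P\otimes R_\alpha)\to\mathcal F^i(P\otimes\bar R_\alpha)$. Then*
$$0\to M_0\to M_1\oplus M_2\to M_{12}\to0$$
*is exact.*

*Proof.* We work inside the forms on $P[x^{\pm1},y^{\pm1}]$. An invertible monomial change of variables preserves $I$ and linear growth. Let $(a,b)$ be the $(x,y)$-part of a weight. Since
$$x^ay^b=x^{a+b}(y/x)^b=y^{a+b}(x/y)^a,$$
each $M_\alpha$ is the part of $\mathcal F^i(P\otimes R_\alpha)$ where $a+b>0$. Split these weights into the sets $b>0$ and $b\le0$. Both sets are stable under scaling by $p^{\pm1}$, and the splitting preserves linear growth.

Suppose $b>0$. Then the integral forms for $R_1$ and $R_{12}$ agree. The integral forms for $R_0$ and $R_2$ also agree: there is no restriction on $d\log x$ and $d\log y$ if $a>0$, there are no forms if $a<0$, and only $d\log y$ is allowed if $a=0$.

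Suppose $b\le0$. Then $a>0$. By symmetry, the integral forms for $R_2$ and $R_{12}$ agree, as do those for $R_0$ and $R_1$.

By (2.1) and Lemma 2.1(3), the sequence is a direct sum of two split exact sequences. ∎

**Lemma 3.3 (symmetric functions).** *Let $e_1,\dots,e_n$ be the elementary symmetric polynomials in $x_1,\dots,x_n$. For every polynomial ring $P$,*
$$\mathcal F^i(P[e_1,\dots,e_n])=\mathcal F^i(P[x_1,\dots,x_n])^{\Sigma_n}.$$

*Proof.* Let $f:Y\to X$ be the corresponding map of affine spaces. It is a $\Sigma_n$-torsor over a dense open $U\subset X$. By (W2), $f^*$ is injective on every $W_m\Omega^i$.

Let $\omega\in W\Omega^i(Y)$ be invariant. By étale descent, $\omega=f^*\eta$ over $U$. By (W3), $\mathrm{tr}(\omega)|_U=n!\,\eta$. So $f^*\mathrm{tr}(\omega)=n!\,\omega$ over $U$, and hence everywhere. This proves the ordinary case.

Give $e_j$ degree $j$ and all other variables degree $1$. Then $f^*$ is injective and graded on each $W_m\Omega^i$. So if $\omega$ has linear growth, then $\mathrm{tr}(\omega)$ does too. This proves the overconvergent case. ∎

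## 4. The derived functor

Let $L^i$ be the left Kan extension of $\mathcal F^i$ from polynomial rings to animated (that is, simplicial commutative) $k$-algebras. It preserves sifted colimits and takes values in $\mathcal D^{\le0}(K)$. No completion is performed. For a finitely generated algebra $A$ there is a natural map
$$L^i(A)\to\mathcal F^i(A), \tag{4.1}$$
which is surjective on $\pi_0$.

The groups $\pi_nL^i(B)$ are modules over the ring $\pi_0L^0(B)$. An element $b\in\pi_0B$ has a Teichmüller class $[b]\in\pi_0L^0(B)$, the image of $[T]$ under $k[T]\to B$. This class is natural, with $[0]=0$ and $[1]=1$. In particular $L^i(0)=0$.

We will repeatedly use the following principle.

> **(P)** Let $R$ be a polynomial ring. A functor from animated $R$-algebras to $\mathcal D(K)$ that preserves sifted colimits and vanishes on polynomial $R$-algebras is zero.

Finite limits, and homotopy invariants under finite groups, commute with colimits in $\mathcal D(K)$. So they may be used to build such functors.

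**Lemma 4.1.** *The map $L^i(B)\to L^i((\pi_0B)_{\rm red})$ is an equivalence.*

*Proof.* View Frobenius as a $k$-linear map $B\to\mathrm{Fr}_*B$. For polynomial $B$ it induces $p^iF$ on $\mathcal F^i$, which is bijective because $FV=VF=p$. By (P), it induces an equivalence on $L^i$ for all $B$. Passing to the colimit gives $L^i(B)\simeq L^i(B_{\rm perf})$. The perfection of an animated $\mathbb F_p$-algebra is discrete [BS, §11]. So $B$ and $(\pi_0B)_{\rm red}$ have the same perfection. ∎

In particular, $L^i$ does not distinguish derived from ordinary tensor products.

**Lemma 4.2.** *The map (4.1) is an equivalence for toric algebras.*

*Proof.* We induct on the number of inverted variables. Suppose the result is known for toric algebras with as many inverted variables as $Q$, and let $x$ be a non-inverted variable of $Q$.

Make $B=Q[y]$ and $B'=Q[1/x][y]$ into $k[t]$-algebras by $t\mapsto1-xy$. Let $B_\bullet$ and $B'_\bullet$ be the bar constructions for their derived tensor products with $k[t]/(t)$. Thus $B_q=B[t_1,\dots,t_q]$, and $B_\bullet$ resolves $Q[1/x]$. By induction,
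$$L^i(Q[1/x])\simeq|\mathcal F^i(B_\bullet)|.$$
Since $B'=Q[1/x][t]$, the augmented simplicial algebra $B'_\bullet\to Q[1/x]$ has an extra degeneracy. Hence $|\mathcal F^i(B'_\bullet)|\simeq\mathcal F^i(Q[1/x])$.

It remains to show that $C_\bullet=\mathcal F^i(B'_\bullet)/\mathcal F^i(B_\bullet)$ is acyclic. This is a simplicial $\mathcal F^0(B_\bullet)$-module. By Lemma 3.1, $[1-xy]$ acts bijectively on it in every degree. But $[1-xy]$ is zero in $\pi_0\mathcal F^0(B_\bullet)$, because the two faces of $[t_1]$ are $[1-xy]$ and $0$. So $\pi_*C_\bullet=0$. ∎

Let $X$ be a variety. Call a $\mathcal D(K)$-valued presheaf $\Phi$ on varieties over $X$ *admissible* if it has the following four properties.

* **(Z)** $\Phi$ is a Zariski sheaf.
* **(N)** $\Phi(U)\simeq\Phi(U_{\rm red})$ for every $U$.
* **(B)** For every map $U\to\mathbb A^2$, with fibre $U_0$ over the origin and $\tilde U=U\times_{\mathbb A^2}\mathrm{Bl}_0\mathbb A^2$,
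$$\Phi(U)\simeq\Phi(\tilde U)\times_{\Phi(\mathbb P^1_{U_0})}\Phi(U_0).$$
* **(S)** For every map $U\to\mathbb A^n/\Sigma_n$, with $U^{\rm sp}=U\times_{\mathbb A^n/\Sigma_n}\mathbb A^n$,
$$\Phi(U)\simeq\Phi(U^{\rm sp})^{h\Sigma_n}.$$

Here $U^{\rm sp}$ is the universal splitting scheme of a monic polynomial over $U$. Admissible presheaves are closed under limits and under $\Phi\mapsto\Phi(-\times_XY)$.

**Proposition 4.3.** *The functor $\operatorname{Spec}A\mapsto L^i(A)$ extends to an admissible presheaf on all varieties.*

*Proof.* Let $R=k[x_1,x_2,y_1,y_2]$ and $g=x_1y_1+x_2y_2$. For an animated $R$-algebra $B$, let $\Psi(B)$ be the total cofibre of $L^i$ applied to the square
$$B,\quad B[1/x_1],\quad B[1/x_2],\quad B[1/x_1x_2].$$
For a polynomial $R$-algebra, Lemma 4.2 and the projectors $\rho_{x_j}$ identify $\Psi(B)$ with the module $H$ of Lemma 3.1. Applying (P) to the cone of $[1-g]$, we see that $[1-g]$ acts invertibly on $\Psi(B)$ for every $B$.

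If $g=1$ in $B$, then $[1-g]$ acts by zero on the homotopy groups of all four corners. So it acts nilpotently on $\pi_*\Psi(B)$, and $\Psi(B)=0$.

This is the Mayer–Vietoris property for every cover of an affine variety by two principal opens. Together with $L^i(0)=0$, it implies Zariski descent on affine varieties [AHW, §§2–3]. So $L^i$ extends uniquely to a Zariski sheaf on all varieties.

The other properties are Zariski local, so let $U=\operatorname{Spec}B$. Property (N) is Lemma 4.1.

For (B), put
$$M_\alpha(B)=\operatorname{fib}\big(L^i(B\otimes^L_{R_0}R_\alpha)\to L^i(B\otimes^L_{R_0}\bar R_\alpha)\big).$$
By (Z) and Lemma 4.1, property (B) says that the square formed by the four $M_\alpha(B)$ is cartesian. For polynomial $R_0$-algebras this follows from Lemmas 3.2 and 4.2. The general case follows from (P).

In the same way, (S) follows from Lemma 3.3 and (P), with $R=k[e_1,\dots,e_n]$. ∎

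## 5. Admissible presheaves satisfy h-descent

Given an admissible $\Phi$, call $U$ *null* if $\Phi(U')=0$ for every $U'\to U$. Anything that maps to a null variety is null.

**Lemma 5.1.** *A variety with an h-cover by null varieties is null.*

*Proof.* By the axioms, $U$ is null whenever one of the following is null: every member of an open cover; $U_{\rm red}$; some $U^{\rm sp}$; or some $\tilde U$. For the last case, note that $U_0\to U$ lifts to $\tilde U$.

If $\tilde U$ comes from a pair of functions $(f,g)$, it is covered by two opens on which $f\mid g$ and $g\mid f$ respectively. Iterating gives the following.

> $(*)$ Fix finitely many functions on $U$. Then $U$ is null if every reduced affine $U'\to U$ on which these functions are pairwise comparable under divisibility is null.

In Steps 1–3 we may assume that $U$ is affine.

*Step 1: closed covers.* Suppose $U$ is the union of null closed subschemes $U_1$ and $U_2$, defined by functions $(f_a)$ and $(g_b)$. Take $U'$ as in $(*)$. On $U'$ we have $f_ag_b=0$. Comparability and reducedness force $f_a=0$ or $g_b=0$ for every pair $(a,b)$. So all the $f_a$ vanish or all the $g_b$ vanish, and $U'$ maps to $U_1$ or $U_2$. Hence $U$ is null.

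*Step 2: blow-ups.* Suppose a closed subscheme $Z$ and the blow-up $\mathrm{Bl}_ZU$ are null. Apply $(*)$ to generators of the ideal of $Z$. On $U'$ this ideal is generated by one element $f$. The zero locus of $f$ maps to $Z$. On the reduced closure of $\{f\ne0\}$ the element $f$ is a nonzerodivisor, so this closure maps to $\mathrm{Bl}_ZU$. By Step 1, $U'$ is null. Hence $U$ is null.

*Step 3: finite surjections.* Suppose $Y\to U$ is finite and surjective, with $Y$ null. Choose algebra generators $b_j$ of $\mathcal O(Y)$ over $\mathcal O(U)$, and monic equations for them. Replacing $U$ by iterated splitting schemes, and $Y$ by its base change, we may assume that these equations split. By Step 1 we may also assume that $U$ is integral.

On a reduced irreducible component of $Y$ dominating $U$, each $b_j$ equals one of the roots, which lie in $\mathcal O(U)$. This component is therefore isomorphic to $U$. So $U$ is null.

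*Step 4: proper surjections.* Suppose $Y\to U$ is proper and surjective, with $Y$ null. We induct on $\dim U$. By Step 1 we may assume that $U$ is integral. Replacing $Y$ by a closed subvariety, we may assume that $Y$ is integral and generically finite over $U$.

By flattening [RG, I.5.2.2], there is a nowhere dense closed subscheme $Z\subset U$ such that the strict transform of $Y$ is flat over $\mathrm{Bl}_ZU$. It is then finite and surjective over $\mathrm{Bl}_ZU$. So $\mathrm{Bl}_ZU$ is null by Step 3. Since $Z$ is null by induction, $U$ is null by Step 2.

Open covers and proper surjections generate the h-topology, so the lemma follows. ∎

For a closed subscheme $Z\subset X$ and a map $U\to X$, put
$$L^i(U,Z)=\operatorname{fib}\big(L^i(U)\to L^i(U\times_XZ)\big).$$

**Proposition 5.2.**

1. *$L^i$ is an h-sheaf.*
2. *If $Y\to X$ is proper and an isomorphism over $X\setminus Z$, then $L^i(X,Z)\simeq L^i(Y,Z)$.*
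3. *Let $Y\to X$ be finite and surjective. If a finite group $G$ acts on $Y$ over $X$, and $Y$ is a $G$-torsor over $X\setminus Z$, then $L^i(X,Z)\simeq L^i(Y,Z)^{hG}$.*

*Proof.* (1) Let $Y\to X$ be an h-cover with Čech nerve $Y_\bullet$. The presheaf
$$U\mapsto\operatorname{fib}\big(L^i(U)\to\operatorname{Tot}L^i(U\times_XY_\bullet)\big)$$
is admissible. The cover splits after base change to any $U$ over $Y$, so $Y$ is null. By Lemma 5.1, $X$ is null.

(2) Use the admissible presheaf $U\mapsto\operatorname{fib}(L^i(U,Z)\to L^i(U\times_XY,Z))$. Clearly $Z$ is null. As $Y\sqcup Z\to X$ is an h-cover, it suffices to show that $Y$ is null. This is clear if $Y\to X$ is a closed immersion, which proves (2) in that case.

In general, for $U$ over $Y$, the projection $U\times_XY\to U$ has a section. This section is a closed immersion and an isomorphism away from $Z$. By the case just proved it induces an equivalence on $L^i(-,Z)$. Hence so does the projection, and $Y$ is null.

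(3) The simplicial map $G^\bullet\times Y\to Y_\bullet$ is termwise finite and an isomorphism away from $Z$. Apply (1) and (2). ∎

## 6. Proof of Theorem B

A *Galois chart* is a connected finite étale Galois cover of an affine space.

**Lemma 6.1.** *The map (4.1) is an equivalence for a Galois chart $\operatorname{Spec}A$.*

*Proof.* Let $G$ be the Galois group and $P=A^G$ the polynomial ring. Put $O=\pi_0L^0(A)$.

We claim that for each $\gamma\ne1$ in $G$, the elements $z-\gamma z$ with $z\in O$ generate the unit ideal. Since $A/P$ is a torsor, there is a relation $\sum_l c_l(a_l-\gamma a_l)=1$ in $A$. Over the polynomial ring $P'=k[C_l,Y_l,Y'_l]$ consider
$$\nu=\Big[\sum_l C_l(Y_l-Y'_l)\Big]-\sum_l[C_l]\big([Y_l]-[Y'_l]\big)\in VW(P').$$
Its weights satisfy $|w|\le2$, and $\nu^n\in V^nW(P')$. So $\sum_n\nu^n$ converges and has linear growth. Thus $1-\nu$ is a unit in $\mathcal F^0(P')$. Under $(C_l,Y_l,Y'_l)\mapsto(c_l,a_l,\gamma a_l)$, its image in $O$ is $\sum_l[c_l]([a_l]-\gamma[a_l])$. This proves the claim.

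We now use a standard argument from the Galois theory of rings [CHR]. Define $\mu_\gamma:O\otimes O\to O$ by $a\otimes b\mapsto a\,\gamma(b)$. For each $\gamma\neq1$, the claim gives an element of $O\otimes O$ on which $\mu_1=1$ and $\mu_\gamma=0$. Write the product of these elements as $\sum_j\alpha_j\otimes\beta_j$. In any $O$-module $M$ with a semilinear $G$-action,
$$m=\sum_j\alpha_j\sum_{\gamma\in G}\gamma(\beta_jm).$$
So $M^G=0$ implies $M=0$.

By Proposition 5.2(3), $(\pi_nL^i(A))^G=\pi_nL^i(P)$. This vanishes for $n>0$, so $L^i(A)$ is discrete. The kernel of the surjection $\pi_0L^i(A)\to\mathcal F^i(A)$ has invariants $\ker(\mathcal F^i(P)\to\mathcal F^i(A))$, which is zero by (W2). So that kernel vanishes too. ∎

Every connected affine variety étale over $\mathbb A^d$ admits a finite étale map to $\mathbb A^d$; see [Ach, §5.2]. To see this, extend the étale coordinates $t_1,\dots,t_d$ to generators $t_1,\dots,t_n$. Run Nagata's proof of Noether normalization with substitutions $t_j\mapsto t_j-t_n^{e^j}$, where $e$ is a large multiple of $p$. These substitutions do not change the $dt_j$.

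Taking Galois closures, each such variety is the quotient of a Galois chart by a free action of a finite group. Moreover, every integral variety has a smooth, generically étale alteration [dJ, Theorem 4.1]. Hence **every variety has an h-cover by finitely many Galois charts**.

**Lemma 6.2.** *For every variety $X$, we have $L^i(X)\in\mathcal D^{\ge0}(K)$.*

*Proof.* For affine varieties étale over an affine space, this follows from Lemma 6.1 and Proposition 5.2(3). By Zariski descent it holds for smooth varieties.

In general we induct on $\dim X$. For nowhere dense $Z$, the induction hypothesis shows that $L^i(X)\in\mathcal D^{\ge0}$ if and only if $L^i(X,Z)\in\mathcal D^{\ge0}$. By (N) and Proposition 5.2(2), applied to the disjoint union of the irreducible components, we may assume that $X$ is integral.

Choose a smooth, generically étale alteration $Y\to X$. Let $X'$ and $Y'$ be the normalizations of $X$ and $Y$ in a Galois closure of $k(Y)/k(X)$, with group $G$. Choose a nowhere dense closed $Z\subset X$ away from which $X'\to X$ is a $G$-torsor and $Y'\to X'$ is an isomorphism. By Proposition 5.2, the map
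$$H^nL^i(X,Z)\longrightarrow H^nL^i(X',Z)\cong H^nL^i(Y',Z)$$
is injective. It factors through $H^nL^i(Y,Z)$. That group vanishes for $n<0$, because $Y$ is smooth and $\dim(Y\times_XZ)<\dim X$. ∎

*Proof of Theorem B.* For a finitely generated algebra $A$, the complex $L^i(A)$ lies in both $\mathcal D^{\le0}$ and $\mathcal D^{\ge0}$, so it is discrete. Take an h-cover of $\operatorname{Spec}A$ by Galois charts $\operatorname{Spec}A_j$. By descent,
$$L^i(A)\to\prod_jL^i(A_j)=\prod_j\mathcal F^i(A_j)$$
is injective. It factors through the surjection (4.1). Therefore
$$L^i(A)\simeq\mathcal F^i(A)\quad\text{for every finitely generated }A.$$

So $L^i$ is a $\mathcal D^{\ge0}$-valued sheaf for both the Zariski topology and the h-topology. In either topology its only cohomology sheaf is $\mathcal F^i$, in degree $0$. It follows that
$$R\Gamma_{\rm Zar}(X,\mathcal F^i)\simeq L^i(X)\simeq R\Gamma_{\rm h}(X,\mathcal F^i),$$
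which proves all the assertions. ∎

## 7. The comparison map

In §§7–8, $\mathcal F^\bullet=W^\dagger\Omega^\bullet[1/p]$, and $E$ is an overconvergent isocrystal on $X/K$.

A *frame* $(U,Y)$ is an affine variety $U$ over $X$ with a closed immersion into a smooth affine $W$-scheme $Y$. Its tube $]U[_Y$ is regarded as a dagger space, open in $\operatorname{Sp}(\mathcal O(Y)^\dagger[1/p])$. We use three standard facts.

* **(R1)** $E$ gives a vector bundle with integrable connection $E_Y$ on $]U[_Y$, compatibly with pullback along morphisms of frames. Functorially in the frame,
$$R\Gamma_{\rm rig}(U,E)\simeq R\Gamma(]U[_Y,E_Y\otimes\Omega^\bullet).$$
See [LS1, LS2], and [GK, Theorem 5.1] for the passage to dagger spaces.
* **(R2)** An étale morphism of frames that is the identity on $U$ induces an isomorphism of tubes. This is the strong fibration theorem [LS1, §3.4].
* **(R3)** $R\Gamma_{\rm rig}(-,E)$ satisfies descent for open covers and proper surjections ([Ts]; [ZB, Theorem 1.1]). So it is an h-sheaf.

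An h-sheaf inverts nilpotent closed immersions, whose Čech nerves are constant. It therefore inverts finite universal homeomorphisms, whose Čech nerves are constant up to nilpotents.

The following construction adapts [DLZ, §4]. Let $U=\operatorname{Spec}A$ be an affine variety over $X$. A finite generating subset $S\subset A$ gives a frame $(U,\mathbb A^S_W)$, with coordinates $T=(T_s)_{s\in S}$. Choose $f_1,\dots,f_r\in W[T]$ lifting generators of $\ker(k[T]\to A)$. The tube is the increasing union of the dagger affinoids with algebras
$$\mathcal T_{S,n}=K\langle T,Z_1,\dots,Z_r\rangle^\dagger/(pZ_j-f_j^n),\qquad n\ge2.$$
The $n$-th affinoid is the locus where $|f|^n\le|p|$ for all $f\in\ker(W[T]\to A)$. So it is independent of the $f_j$ and functorial in $(A,S)$.

**Lemma 7.1.** *There is a map of differential graded algebras $\theta:\Omega^\bullet_{\mathcal T_{S,2}}\to\mathcal F^\bullet(A)$ with $\theta(T_s)=[s]$, natural in $(A,S)$.*

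*Proof.* In $W(k[T])$ write $f_j([T])=[\bar f_j]+V\xi_j$. Send $T_s\mapsto[T_s]$ and $Z_j\mapsto V(\xi_j^2)$. These elements have bounded weights, by Lemma 2.1(1). Modulo $p^m$, an element of $W\langle T,Z\rangle^\dagger$ is a polynomial of degree $O(m)$. Passing to the limit over $m$, we obtain a map
$$\Omega^\bullet_{W\langle T,Z\rangle^\dagger}\to W^\dagger\Omega^\bullet_{k[T]}\to W^\dagger\Omega^\bullet_A .$$
It kills $pZ_j-f_j^2$, since $(V\xi_j)^2=pV(\xi_j^2)$. Inverting $p$ gives $\theta$.

In degree $0$, $\theta$ is a bounded map to the normed ring $W(A)[1/p]=W(A_{\rm red})[1/p]$. The subring $K[T]$ is dense in $\mathcal T_{S,2}$, and the $dT_s$ generate the differentials. So $\theta$ is determined by continuity in degree $0$ and the values $\theta(T_s)$. This gives independence of choices and naturality. ∎

Let $E_{S,n}$ be the finite projective $\mathcal T_{S,n}$-module given by $E$. By (R1) and the acyclicity of dagger affinoids [GK, §3], $R\Gamma_{\rm rig}(U,E)$ is computed by
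$$\operatorname{Cone}\Big(\prod_{n\ge2}E_{S,n}\otimes\Omega^\bullet\xrightarrow{\,1-\mathrm{res}\,}\prod_{n\ge2}E_{S,n}\otimes\Omega^\bullet\Big)[-1].$$
Define
$$E^W(A)=E_{S,2}\otimes_{\mathcal T_{S,2},\,\theta}\mathcal F^0(A),$$
with the connection induced by $\theta$. Projection to the factor $n=2$, followed by $\theta$, maps the complex above to $E^W(A)\otimes_{\mathcal F^0(A)}\mathcal F^\bullet(A)$.

Enlarging $S$ induces a quasi-isomorphism on the source and an isomorphism on the target. Taking the filtered colimit over $S$, we get a map of presheaves of complexes on affine varieties over $X$:
$$c_U:R\Gamma_{\rm rig}(U,E)\longrightarrow E^W(A)\otimes_{\mathcal F^0(A)}\mathcal F^\bullet(A). \tag{7.1}$$

By construction, $E^W(A)$ is finite projective, and $E^W(A')=E^W(A)\otimes_{\mathcal F^0(A)}\mathcal F^0(A')$ for $A\to A'$. By Theorem B, each term of the target of (7.1) has an exact augmented Čech complex for every h-cover of affines. So both sides of (7.1) are h-sheaves with values in $\mathcal D^{\ge0}(K)$.

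## 8. Proof of Theorem A

### Forms with large denominators

Let $P=k[T_1,\dots,T_d]$, $\mathcal P=K\langle T_1,\dots,T_d\rangle^\dagger$ and $N=\mathcal F^\bullet(P)$. For a weight $w$, let $u(w)$ be the least $u\ge0$ such that $p^uw$ is integral. For a form of weight $w$, let $v$ denote the least valuation of its coefficients in the basis of products of the $\ell_j$.

For each $w$ with $u(w)>0$, choose $j$ with $v_p(w_j)=-u(w)$. On forms of weight $w$ put $\kappa=w_j^{-1}\iota_j$, where $\iota_j$ is the contraction dual to $\ell_j$. Then
$$d\kappa+\kappa d=1,\qquad \kappa^2=0,\qquad v(\kappa\omega)\ge v(\omega)+u(w). \tag{8.1}$$

Let $\Lambda_w\subset\Lambda$ be the subalgebra generated by the $\ell_j$ with $w_j>0$, and write $u=u(w)$. We have
$$I_{P,w}=p^uT^w\Lambda_w+d(p^uT^w\Lambda_w).$$
This is clear for $u=0$ and follows from (8.1) for $u>0$. Hence the weight-$w$ part of $V^mI_P+dV^mI_P$ is $p^{\max(m-u,0)}I_{P,w}$.

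Therefore $N$ consists of the formal sums $\sum_{w\ge0}\omega_w$, with $\omega_w\in T^w\Lambda_w[1/p]$, such that for some $\epsilon>0$ and some $c$,
$$\min\{v(\omega_w),v(d\omega_w)\}\ge\max\{0,\ \epsilon|w|-u(w)\}-c\quad\text{for all }w. \tag{8.2}$$

Write $N=N_{\le s}\oplus N_{>s}$ according as $u(w)\le s$ or $u(w)>s$. By (8.2), $N_{\le s}$ is the de Rham complex of
$$\mathcal P_s=K\langle T_1^{1/p^s},\dots,T_d^{1/p^s}\rangle^\dagger .$$
Both summands are differential graded modules over $N_{\le0}=\Omega^\bullet_{\mathcal P}$.

**Lemma 8.1.** *Let $M$ be a finite projective $\mathcal P$-module with an integrable connection. Then $M\otimes_{\mathcal P}N_{>s}$ is acyclic for $s\gg0$.*

*Proof.* The ring $W\langle T\rangle^\dagger$ is regular noetherian of finite dimension, and $p$ lies in its Jacobson radical. Its finite projective modules are free, by Quillen–Suslin modulo $p$ and Nakayama's lemma. So $M$ has a finite free resolution and is stably free. After adding trivial connections, we may assume that $M=\mathcal P^r$ and $\nabla=d+\Gamma$.

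We use a homological perturbation argument. The components of $\Gamma$ have integral weights $a$ and satisfy $v(\Gamma_a)\ge\epsilon_0|a|-c_0$ for some $\epsilon_0>0$ and $c_0\ge0$. Take $s\ge c_0$.

For $0<\epsilon\le\epsilon_0$, let $N(\epsilon,c)$ be the group of $r$-tuples of formal sums, supported on weights with $u(w)>s$, such that
$$v(\omega_w)\ge\max\{u(w),\ \epsilon|w|\}-c\quad\text{for all }w.$$
By (8.2), $N(\epsilon,c)\subset N_{>s}^{\oplus r}$. By (8.1) and (8.2), $\kappa$ sends each element of $N_{>s}^{\oplus r}$ into some $N(\epsilon,c)$.

Adding an integral weight does not change $u(w)$. So $\Gamma$ maps $N(\epsilon,c)$ into $N(\epsilon,c+c_0)$, and
$$\kappa\Gamma\big(N(\epsilon,c)\big)\subset N(\epsilon,c-1).$$
The geometric series in $-\kappa\Gamma$ therefore converges, and $1+\kappa\Gamma$ is bijective on $N_{>s}^{\oplus r}$.

Whenever $\kappa\eta=0$, (8.1) gives $\kappa\nabla\eta=(1+\kappa\Gamma)\eta$. Now let $\nabla\omega=0$, and put $\eta=(1+\kappa\Gamma)^{-1}\kappa\omega$. Then $\eta=\kappa(\omega-\Gamma\eta)$, so $\kappa\eta=0$ and $\kappa\nabla\eta=\kappa\omega$. The form $\omega'=\omega-\nabla\eta$ is thus killed by both $\kappa$ and $\nabla$. Hence $(1+\kappa\Gamma)\omega'=\kappa\nabla\omega'=0$, and $\omega=\nabla\eta$. ∎

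### Galois charts

**Proposition 8.2.** *The map $c_U$ is a quasi-isomorphism if $U=\operatorname{Spec}A$ is a Galois chart.*

*Proof.* Let $A/P$ have Galois group $G$. Lift $U$ to an affine étale $\mathbb A^d_W$-scheme $Y$. The weak completion $\mathcal O(Y)^\dagger$ is the finite étale lift of $A$ over $W\langle T\rangle^\dagger$, and the $G$-torsor structure lifts to it uniquely. (These are the standard finiteness and henselian properties of weak completions; see [MW].) Put $\mathcal A=\mathcal O(Y)^\dagger[1/p]$. Let $M$ be the $\mathcal A$-module with connection given by $E$ on $]U[_Y=\operatorname{Sp}\mathcal A$.

Choose a $G$-stable generating set $S=\{T_1,\dots,T_d\}\sqcup S'$ of $A$. Consider the morphisms of frames
$$(U,\mathbb A^S_W)\longleftarrow(U,Y\times\mathbb A^{S'}_W)\longrightarrow(U,Y).$$
The first is étale. By (R2) we obtain a map
$$q:\ ]U[_{\mathbb A^S}\ \to\operatorname{Sp}\mathcal A$$
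over $\operatorname{Sp}\mathcal P$, compatible with specialization to $U$. By (R1), $q^*M=E_{\mathbb A^S}$, and $q^*$ is an isomorphism on de Rham cohomology.

The map $q$ is $G$-equivariant. Indeed, its source is reduced, and a $\bar K$-point of $\operatorname{Sp}\mathcal A$ is determined by its image in $\operatorname{Sp}\mathcal P$ and its reduction in $U(\bar k)$.

So $\theta q^*:\mathcal A\to\mathcal F^0(A)$ is a $G$-equivariant map of $\mathcal P$-algebras. By Theorem B, $\mathcal F^\bullet(A)^G=N$. Galois descent for $\mathcal A/\mathcal P$ now gives $\mathcal F^\bullet(A)=\mathcal A\otimes_{\mathcal P}N$. Hence $c_U\circ q^*$ is the inclusion
$$M\otimes_{\mathcal P}N_{\le0}\longrightarrow M\otimes_{\mathcal P}N .$$
By Lemma 8.1, it suffices to show that $M\otimes_{\mathcal P}N_{\le0}\to M\otimes_{\mathcal P}N_{\le s}$ is a quasi-isomorphism for every $s$.

Let $(U_s,Y_s)$ be the base change of $(U,Y)$ along $W[T]\to W[T^{1/p^s}]$. It is a frame with tube $\operatorname{Sp}(\mathcal A\otimes_{\mathcal P}\mathcal P_s)$. By (R1), the map in question is the pullback
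$$R\Gamma_{\rm rig}(U,E)\to R\Gamma_{\rm rig}(U_s,E).$$
Since $U_s\to U$ is a finite universal homeomorphism, this is a quasi-isomorphism by (R3). ∎

*Proof of Theorem A.* The map (7.1) is a map of $\mathcal D^{\ge0}$-valued h-sheaves. It is an equivalence on Galois charts, and every variety has an h-cover by these. So it is an isomorphism on cohomology sheaves, and hence an equivalence on every affine variety over $X$.

Take the homotopy limit over the affine varieties over $X$. By Zariski descent and Theorem B, this gives
$$R\Gamma_{\rm rig}(X/K,E)\xrightarrow{\ \sim\ }R\Gamma(X,E^W\otimes W^\dagger\Omega^\bullet_{X,\mathbb Q}),$$
functorially in $(X,E)$. For the trivial isocrystal, $E^W=W^\dagger\mathcal O_{X,\mathbb Q}$. Since $X$ is noetherian, its cohomology commutes with $\otimes\,\mathbb Q$. This gives the first assertion. ∎

The construction is also natural under automorphisms of $k$. For trivial coefficients it therefore commutes with the absolute Frobenius.

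## 9. Proof of Corollary C

We use two results for a smooth projective variety $Y$.

* The natural map $R\Gamma(Y,W^\dagger\Omega^\bullet_Y)\to R\Gamma(Y,W\Omega^\bullet_Y)$ is a quasi-isomorphism [LZ].
* The space $H^j(Y,W\Omega^i_Y)_{\mathbb Q}$ is finite-dimensional, and Frobenius acts on it with slopes in $[i,i+1)$ [Il, II.3].

Let $X$ be proper. By [dJ], it has a proper hypercovering by smooth projective varieties. By Theorem B, the cohomology of $W\Omega^i_{\mathbb Q}$ and of $W^\dagger\Omega^i_{\mathbb Q}$ can be computed on this hypercovering. The same holds for the full complexes. The first result above and Theorem A then give a functorial, Frobenius-equivariant quasi-isomorphism
$$R\Gamma_{\rm rig}(X/K)\xrightarrow{\ \sim\ }R\Gamma(X,W\Omega^\bullet_X)_{\mathbb Q}.$$
The second result and the spectral sequence of the hypercovering show that $H^j(X,W\Omega^i_X)_{\mathbb Q}$ is finite-dimensional, with slopes in $[i,i+1)$.

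Both conclusions also hold for $Z$. The map $W\Omega^\bullet_X\to W\Omega^\bullet_Z$ is surjective, and $R\Gamma_{{\rm rig},c}(X\setminus Z)$ is the fibre of $R\Gamma_{\rm rig}(X)\to R\Gamma_{\rm rig}(Z)$. We obtain a Frobenius-equivariant spectral sequence
$$E_1^{ij}=H^j(X,W\Omega^i_{X,Z})_{\mathbb Q}\ \Longrightarrow\ H^{i+j}_{{\rm rig},c}((X\setminus Z)/K).$$
By the long exact sequence for $X$ and $Z$, each $E_1^{ij}$ is finite-dimensional with slopes in $[i,i+1)$. These intervals are disjoint. So all differentials vanish, and $E_1^{i,n-i}$ is the part of $H^n_{{\rm rig},c}((X\setminus Z)/K)$ with slopes in $[i,i+1)$. ∎
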